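\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\sw}{{\mathfrak{sl}}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\zb}{{\mathbf z}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Cartan currents and fusion products]{The spectra of Cartan
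currents and the Feigin--Loktev conjecture on fusion products}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that fusion products of irreducible modules, and even their
graded characters, can depend on the evaluation parameters. This
disproves the conjecture of Feigin and Loktev for every simple Lie
algebra of rank at least three. The proof uses a construction related to the $q$--characters at
$q=1$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a simple complex Lie algebra $\g$, and write $\g[t]=\g\otimes\C[t]$
for its current algebra. Given irreducible finite-dimensional
$\g$--modules $V(\la_1),\ldots,V(\la_n)$ and distinct complex numbers
$z_1,\ldots,z_n$, let $\g[t]$ act on the tensor product by evaluation at
$z_j$ in the $j$th factor. The product of the highest weight vectors is
cyclic, so the degree in $t$ filters the tensor product. The associated
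graded $\g[t]$--module
$$
V(\la_1)*\cdots*V(\la_n)
$$
is the {\em fusion product} of B.~Feigin and S.~Loktev \cite{FL}. Its
graded multiplicities refine the tensor product multiplicities and
generalize the Kostka polynomials.

A basic question about this construction is whether the result depends
on $z_1,\ldots,z_n$. Feigin and Loktev conjectured that it does not. For
$n\leq2$ this follows from an affine change of $t$. For general $n$ the
conjecture is known when $\g=\sw_2$ \cite{FL,FF,CV}. In higher rank it has
been proved for symmetric powers \cite{Ke} and fundamental modules
\cite{CL} of $\sw_N$. Independence of the parameters has also been
established for Demazure modules of a common level \cite{FoL,CV} and for
Kirillov--Reshetikhin modules \cite{AK,DK,N}. In these cases the fusion
product, or its graded character, is identified with an object whose
definition involves no parameters. We are not aware of an earlier
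counterexample for a simple Lie algebra.

In this paper we prove that the conjecture is false for every $\g$ of rank
at least three. For $\g=\sw_4$ our examples are built from the weights
$$
\mu_1=2\om_1+\om_2,\quad \mu_2=\om_2+2\om_3,\quad \mu_3=\om_1+\om_3,\quad
\La=2\om_1+4\om_2+2\om_3 .
$$
We show that the ratio $(z_3-z_1)/(z_3-z_2)$ can be recovered from the
isomorphism class of
$$
V(\mu_1)*V(\mu_2)*V(\mu_3)*V(\La)^{*5}
$$
(Theorem~\ref{moduli}). Thus one list of highest weights gives a continuum
of non-isomorphic fusion products. It follows that the associativity of
fusion, also conjectured in \cite{FL}, fails.

One might still hope that the graded character is independent of the
parameters. This is false as well: for $m\geq2$ the fusion product
$$
V(\mu_1)^{*m}*V(\mu_2)^{*m}*V(\mu_3)^{*m}*V(\La)^{*(10m-5)}
$$
has at least $\lfloor m/2\rfloor+1$ different graded characters
(Theorem~\ref{jump}).

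Our method is related to the $q$--characters of E.~Frenkel and N.~Reshetikhin
\cite{FR} (see also \cite{Kn}). Their idea is to replace the weights of a
module by the joint spectrum of all the Cartan currents. A monomial of a
$q$--character then records which roots have been subtracted from the
highest weight, together with a spectral parameter for each of them. At
$q=1$ this description is elementary. A product of $r$
root currents, applied to the highest weight vector, splits into joint
eigenvectors, and the spectral parameters of these form a finite set
$X\subset\C^r$. We show that, after some auxiliary factors are added, the
polynomial functions on $X$, filtered by degree, split off from the
filtered tensor product. Both theorems are thereby reduced to problems of
interpolation on one explicit subset of $\C^4$.

Some other ingredients also have a history. Filtered rings of functions on
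finite sets were used by Garsia and Procesi \cite{GP}, and were related to
fusion products in \cite{FL,Ke}. The auxiliary factors serve to make the
fusion filtration detect the PBW filtration studied in \cite{FFL}; a
connection between these filtrations for two factors is due to Fourier
\cite{Fo}. For the graded characters we use the Cayley--Bacharach theorem
(see \cite{EGH}) and the relations among three polynomials in one variable,
as in \cite{CSC}. The special cases that we need are proved below.

We do not decide the conjecture for $\g$ of rank two, or for products of
three to seven factors.

Here is the plan of the paper. Sect.~2 fixes the notation and recalls the
conjecture. In Sect.~3 we define the set $X$ and relate it to the fusion
filtration. In Sect.~4 we choose the roots and the highest weights. The
dependence of the module on the parameters is proved in Sect.~5, and that
of the graded character in Sect.~6.

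\section{Background}

\subsection{Roots and weights}

We fix a triangular decomposition $\g=\n_-\oplus\h\oplus\n_+$, with simple
roots $\al_i$, simple coroots $\al_i^\vee$ and fundamental weights $\om_i$,
$i\in I$. Let $(\cdot,\cdot)$ be an invariant form that is positive
definite on the real span of the roots. For each positive root $\ga$ we
choose a non-zero $f_\ga\in\n_-$ of weight $-\ga$. The set of $i\in I$ such
that $\al_i$ occurs in $\ga$ is denoted by $\supp\ga$.

For a dominant weight $\la=\sum l_i\om_i$, let $V(\la)$ be the irreducible
module with highest weight vector $v_\la$. We use three standard facts
(see \cite{H}).
\begin{itemize}
\item[(a)] $f_\ga v_\la\neq0$ if and only if $l_i>0$ for some
$i\in\supp\ga$.
\item[(b)] No weight of $V(\la)$ is longer than $\la$. Hence $\la-\eta$ is
not a weight if $(\eta,\eta)>2(\la,\eta)$.
\item[(c)] The annihilator of $v_\la$ in $U(\n_-)$ is the left ideal
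generated by the elements $f_{\al_i}^{l_i+1}$, $i\in I$.
\end{itemize}

\subsection{Fusion products}

Let $\Conf_n$ be the set of $\zb=(z_1,\ldots,z_n)\in\C^n$ with distinct
coordinates. We write $V(\la)_z$ for the $\g[t]$--module $V(\la)$ on which
$y\otimes g(t)$ acts as $g(z)y$. For $\zb\in\Conf_n$ set
\begin{equation}\label{V}
V=V(\la_1)_{z_1}\otimes\cdots\otimes V(\la_n)_{z_n},\qquad
v=v_{\la_1}\otimes\cdots\otimes v_{\la_n}.
\end{equation}
By Lagrange interpolation, $v$ generates $V$. The algebra $U(\g[t])$ is
graded by the degree in $t$, and we put
$$
F_d=U(\g[t])_{\leq d}\,v=U(\n_-[t])_{\leq d}\,v,\qquad F_{-1}=0 .
$$
The two expressions agree because $\h[t]\oplus\n_+[t]$ preserves $\C v$.

\begin{definition}[\cite{FL}]
The {\em fusion product} of $V(\la_1),\ldots,V(\la_n)$ with parameters
$\zb$ is the graded $\g[t]$--module $\bigoplus_{d\geq0}F_d/F_{d-1}$.
\end{definition}

The notation $V(\la)^{*m}$ means that the factor $V(\la)$ is listed $m$
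times, each time with its own parameter. We write $V[\eta]$ and $F_d[\eta]$
for the subspaces whose weight is that of $v$ minus $\eta$. To know the
graded character of the fusion product is the same as to know all the
numbers $\dim F_d[\eta]$.

\begin{conj}[\cite{FL}]
Up to isomorphism, the fusion product of $V(\la_1),\ldots,V(\la_n)$ does not
depend on $\zb\in\Conf_n$.
\end{conj}

\subsection{Spectra of the Cartan currents}

A tensor product of vectors of weights $\nu_1,\ldots,\nu_n$ in \eqref{V} is
a joint eigenvector of $\h[t]$. The eigenvalue of $h\otimes g(t)$ on it is
$\sum_j\nu_j(h)g(z_j)$. Following \cite{FR}, we encode this eigenvalue by
the monomial
$$
\prod_{j=1}^n\prod_{i\in I}Y_{i,z_j}^{\nu_j(\al_i^\vee)} .
$$
The sum of these monomials over a basis of such tensors is the
$q$--character of $V$ at $q=1$. Forgetting the second index of $Y_{i,z}$
gives the ordinary character.

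Set $A_{\ga,z}=\prod_iY_{i,z}^{\ga(\al_i^\vee)}$. Applying $f_\ga$ in the
$j$th factor multiplies the monomial by $A_{\ga,z_j}^{-1}$.

\subsection{Polynomials on finite sets}

For a finite set $X\subset\C^r$, let $H_X(d)$ be the dimension of the space
of functions on $X$ given by polynomials in $t_1,\ldots,t_r$ of total degree
at most $d$. This is the {\em Hilbert function} of $X$.

A {\em box} is a product $B=B_1\times\cdots\times B_r$ of non-empty finite
subsets of $\C$. For a function $g$ on $B$, the divided difference is
$$
\pa_B(g)=\sum_{x\in B}g(x)\prod_{a=1}^r\ \prod_{b\in B_a\setminus\{x_a\}}
(x_a-b)^{-1}.
$$
Part (2) of the next lemma is the Cayley--Bacharach theorem for a box.

\begin{lem}\label{box}
Let $B$ be a box, and put $D=\sum_a(|B_a|-1)$.

{\em (1)} If $p$ is a polynomial of degree at most $D$, then $\pa_B(p)$ is
the coefficient of $\prod_at_a^{|B_a|-1}$ in $p$.

{\em (2)} Let $X\subset B$, and let $d,e\geq0$ satisfy $d+e=D-1$. The
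functions on $B$ that vanish outside $X$ and are given by polynomials of
degree at most $e$ form a space of dimension $|X|-H_X(d)$.
\end{lem}

\begin{proof}
In one variable, Lagrange's formula gives $\pa_B(t^k)=0$ for $k<|B|-1$ and
$\pa_B(t^{|B|-1})=1$. A monomial of degree at most $D$, other than the one
in (1), has some exponent $k_a<|B_a|-1$. This proves (1).

Let ${\mathcal P}_d$ be the space of functions on $B$ given by polynomials
of degree at most $d$. Reduction modulo the polynomials
$\prod_{b\in B_a}(t_a-b)$ does not raise the degree. Hence the monomials
$\prod t_a^{k_a}$ with $k_a<|B_a|$ and $\sum k_a\leq d$ form a basis of
${\mathcal P}_d$. The substitution $k_a\mapsto|B_a|-1-k_a$ shows that
$\dim{\mathcal P}_d+\dim{\mathcal P}_e=|B|$.

The bilinear form $\pa_B(gg')$ on functions on $B$ is non-degenerate. By (1)
and the dimension count, ${\mathcal P}_e$ is the orthogonal complement of
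${\mathcal P}_d$. The functions supported on $X$ and orthogonal to
${\mathcal P}_d$ form a space of dimension $|X|-H_X(d)$, which gives (2).
\end{proof}

\section{The spectrum of a product of root currents}

\subsection{Adapted weights}

In this section $\Ga=(\ga_1,\ldots,\ga_r)$ is a sequence of distinct
positive roots such that $f_{\ga_1},\ldots,f_{\ga_r}$ commute. For
$S\subset\{1,\ldots,r\}$ we put $f_S=\prod_{a\in S}f_{\ga_a}$.

\begin{definition}
Let $\la=\sum l_i\om_i$ be dominant. The set $S$ is {\em matched} to $\la$
if there is a map $\sigma:S\to I$ such that $\sigma(a)\in\supp\ga_a$ for all
$a\in S$, and $|\sigma^{-1}(i)|\leq l_i$ for all $i\in I$. The weight $\la$
is {\em adapted} to $\Ga$ if $f_Sv_\la=0$ for every $S$ that is not matched
to $\la$.
\end{definition}

\begin{lem}\label{dual}
Suppose that $S$ is matched to $\la$. Then there is
$\xi_{\la,S}\in V(\la)^*$ with the following property. For any positive
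roots $\delta_1,\ldots,\delta_k$ with $k\leq|S|$, the number
$\xi_{\la,S}(f_{\delta_1}\cdots f_{\delta_k}v_\la)$ equals $1$ if
$(\delta_1,\ldots,\delta_k)$ is a permutation of $(\ga_a)_{a\in S}$, and
equals $0$ otherwise.
\end{lem}

\begin{proof}
Embed $V(\la)$ in $\bigotimes_iV(\om_i)^{\otimes l_i}$, sending $v_\la$ to
the product of the highest weight vectors. Using $\sigma$, assign to each
$a\in S$ its own tensor factor $V(\om_{\sigma(a)})$. By (a), this factor has
a functional that equals $1$ on $f_{\ga_a}v_{\om_{\sigma(a)}}$ and vanishes
on all other weight spaces. On each remaining factor take the coefficient of
the highest weight vector. Let $\xi_{\la,S}$ be the restriction of the
product of these functionals.

Expand $f_{\delta_1}\cdots f_{\delta_k}v_\la$ by distributing the root
vectors among the factors. A term contributes only if each of the $|S|$
assigned factors receives a root vector. As $k\leq|S|$, each of them then
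receives exactly one, and in the factor of $a$ it must be $f_{\ga_a}$. Since
the roots $\ga_a$ are distinct, there is at most one such term.
\end{proof}

\subsection{Definition of the spectrum}

Let $V$ and $v$ be as in \eqref{V}, with all the weights $\la_j$ adapted to
$\Ga$. For $x\in\{z_1,\ldots,z_n\}^r$ set
$$
S_j(x)=\{a\mid x_a=z_j\},\qquad
v_x=f_{S_1(x)}v_{\la_1}\otimes\cdots\otimes f_{S_n(x)}v_{\la_n}.
$$
If $v_x\neq0$, it is a joint eigenvector of $\h[t]$. Its monomial is that of
$v$ multiplied by $A_{\ga_1,x_1}^{-1}\cdots A_{\ga_r,x_r}^{-1}$.

\begin{definition}
The {\em spectrum} of $\Ga$ in $V$ is the set $X$ of all
$x\in\{z_1,\ldots,z_n\}^r$ with $v_x\neq0$.
\end{definition}

By Lemma~\ref{dual} and the definition of an adapted weight, $x\in X$ if and
only if $S_j(x)$ is matched to $\la_j$ for every $j$.

Define a linear map $p\mapsto f_\Ga[p]$ from $\C[t_1,\ldots,t_r]$ to
$U(\n_-[t])$ by
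$$
f_\Ga[t_1^{k_1}\cdots t_r^{k_r}]=(f_{\ga_1}\otimes t^{k_1})\cdots
(f_{\ga_r}\otimes t^{k_r}).
$$
For $h\in\h$ put $\ell_h=\sum_a\ga_a(h)t_a$. Then
\begin{equation}\label{expand}
f_\Ga[p]\,v=\sum_{x\in X}p(x)v_x,\qquad
\big[h\otimes t,f_\Ga[p]\big]=-f_\Ga[\ell_h\,p].
\end{equation}

\begin{lem}\label{separate}
There are functionals $\xi_x\in V^*$, $x\in X$, such that
$\xi_x(v_{x'})=\delta_{x,x'}$ and
$$
\xi_x\big((f_{\delta_1}\otimes g_1)\cdots(f_{\delta_k}\otimes g_k)\,v\big)=0
$$
for all $g_1,\ldots,g_k\in\C[t]$, whenever $k\leq r$ and
$(\delta_1,\ldots,\delta_k)$ is not a permutation of $\Ga$.
\end{lem}

\begin{proof}
Take $\xi_x=\bigotimes_j\xi_{\la_j,S_j(x)}$. Consider a tensor obtained from
$v$ by applying $k_j$ root vectors in the $j$th factor, where
$\sum k_j\leq r$. By Lemma~\ref{dual}, $\xi_x$ kills it unless
$k_j\geq|S_j(x)|$ for all $j$. Since $\sum|S_j(x)|=r$, these inequalities
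are then equalities. In that case the value is $1$ if, for every $j$, the
roots applied in the $j$th factor are the $\ga_a$ with $a\in S_j(x)$.
Otherwise it is $0$. Both assertions follow.
\end{proof}

\subsection{The spectrum and the filtration}\label{aux}

The vector $f_\Ga[p]v$ may have a lower degree in the fusion filtration than
the function $p$ has on $X$. The reason is that it can also be written
through products of more than $r$ root currents. We now add auxiliary
factors which force such products to have large degree.

Put
\begin{equation}\label{beta}
\beta=\ga_1+\cdots+\ga_r=\sum_ib_i\al_i,\qquad\La=\sum_ib_i\om_i .
\end{equation}
Let $K\geq1$ and $\zb\in\Conf_{n+K}$. Set
$$
W=V(\La)_{z_{n+1}}\otimes\cdots\otimes V(\La)_{z_{n+K}},\qquad
w=v_\La^{\otimes K},\qquad\wt v=v\otimes w .
$$
From now on $F_d$ denotes the filtration of $V\otimes W$ generated by
$\wt v$, while $X$ is still the spectrum of $\Ga$ in $V$. Let
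$$
\pi(t)=(t-z_{n+1})\cdots(t-z_{n+K}),\qquad\Pi=\pi(t_1)\cdots\pi(t_r).
$$
The Lie algebra $\n_-\otimes\pi\C[t]$ acts on $W$ by zero. Therefore
\begin{equation}\label{expand2}
f_\Ga[\Pi p]\,\wt v=\sum_{x\in X}\Pi(x)p(x)\,v_x\otimes w,
\end{equation}
and here $\Pi(x)\neq0$ for all $x\in X$.

\begin{prop}\label{key}
Let $0\leq d<K$.

{\em (1)} The vector $f_\Ga[\Pi p]\,\wt v$ lies in $F_{rK+d}$ if and only if
$p$ coincides on $X$ with a polynomial of degree at most $d$.

{\em (2)} We have
$$
\dim F_{rK+d}[\beta]=H_X(d)+R_d(\zb),
$$
where $R_d$ is a lower semicontinuous integer-valued function on
$\Conf_{n+K}$.
\end{prop}

For the proof we use the basis of $\n_-[t]$ formed by the elements
$$
f_\ga\otimes t^k\quad(0\leq k<K),\qquad f_\ga\otimes\pi t^k\quad(k\geq0).
$$
We call them {\em low} and {\em high}, and give them the degrees $k$ and
$K+k$, respectively. Order the basis so that the low elements come first. An
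ordered monomial then has the form ${\mathbf a}{\mathbf b}$, where
${\mathbf a}$ is a monomial in the low elements and ${\mathbf b}$ is a
monomial in the high ones. The leading terms of these monomials form a
homogeneous PBW basis. Hence the ordered monomials of degree at most $N$ form
a basis of $U(\n_-[t])_{\leq N}$, for every $N$. We denote the weight of
${\mathbf a}$ by $-|{\mathbf a}|$.

\begin{lem}\label{free}
Let $y_{\mathbf a}\in V[\beta-|{\mathbf a}|]$, where ${\mathbf a}$ runs over
the ordered monomials in the low elements. If
$\sum_{\mathbf a}{\mathbf a}\,(y_{\mathbf a}\otimes w)=0$, then all
$y_{\mathbf a}$ are zero.
\end{lem}

\begin{proof}
The monomials ${\mathbf a}$ map to a basis of
$U(\n_-\otimes\C[t]/(\pi))\simeq U(\n_-)^{\otimes K}$. If
$y_{\mathbf a}\neq0$, the coefficient of $\al_i$ in $|{\mathbf a}|$ is at
most $b_i$ for each $i$. By (c), the map $U(\n_-)^{\otimes K}\to W$ given by
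the action on $w$ is injective in such weights. So the corresponding vectors
${\mathbf a}w$ are linearly independent.

Suppose that some $y_{\mathbf a}$ is non-zero. Among the weights
$|{\mathbf a}|$ with $y_{\mathbf a}\neq0$, let $\eta$ have maximal height.
The component of the given sum in $V\otimes W[\eta]$ is
$\sum_{|{\mathbf a}|=\eta}y_{\mathbf a}\otimes{\mathbf a}w$. It is non-zero,
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
The space $F_{rK+d}[\beta]$ is spanned by the vectors
${\mathbf a}{\mathbf b}\,\wt v={\mathbf a}({\mathbf b}v\otimes w)$, where
${\mathbf a}{\mathbf b}$ has weight $-\beta$ and degree at most $rK+d$. Let
$E$ be the span of those for which ${\mathbf a}=1$ and the roots of
${\mathbf b}$ are a permutation of $\Ga$. Let $E'$ be the span of all the
others. Since the $f_{\ga_a}$ commute,
$$
E=\{f_\Ga[\Pi p]\,\wt v\mid\deg p\leq d\}.
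$$
Let $L$ be the span of the vectors $v_x\otimes w$, $x\in X$. They are
linearly independent by Lemma~\ref{separate}. Formula \eqref{expand2} thus
gives $E\subset L$ and $\dim E=H_X(d)$.

We claim that $E'\cap L=0$. Let $y\otimes w$ lie in this intersection. By
Lemma~\ref{free}, $y$ is a linear combination of vectors ${\mathbf b}v$,
where $\deg{\mathbf b}\leq rK+d$ and the roots of ${\mathbf b}$ are not a
permutation of $\Ga$. Each high element has degree at least $K$, and $d<K$.
So ${\mathbf b}$ has at most $r$ factors. Lemma~\ref{separate} gives
$\xi_x(y)=0$ for all $x\in X$. As $y$ is a combination of the $v_x$, we get
$y=0$.

It follows that $F_{rK+d}[\beta]=E\oplus E'$ and $F_{rK+d}\cap L=E$. The
second equality and \eqref{expand2} prove (1). The space $E'$ is spanned by
finitely many vectors of a fixed vector space, each depending polynomially on
$\zb$. Hence $R_d(\zb)=\dim E'$ is lower semicontinuous, and (2) follows.
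\end{proof}

\section{Four roots and three weights}

\subsection{The roots}

For the rest of the paper $\g$ has rank at least three. Its Dynkin diagram
then contains a connected subdiagram with three vertices, which has type
$A_3$, $B_3$ or $C_3$. We fix one and number its vertices $1,2,3$ in the
usual way. In the standard orthonormal coordinates for this root subsystem,
$\al_1=\ep_1-\ep_2$ and $\al_2=\ep_2-\ep_3$. We take $r=4$ and define $\Ga$
by the table
$$
\begin{array}{c|c|cccc}
&\al_3&\ga_1&\ga_2&\ga_3&\ga_4\\ \hline
A_3&\ep_3-\ep_4&\ep_2-\ep_3&\ep_2-\ep_4&\ep_1-\ep_3&\ep_1-\ep_4\\
B_3&\ep_3&\ep_2-\ep_3&\ep_2&\ep_1-\ep_3&\ep_1+\ep_2\\
C_3&2\ep_3&\ep_2-\ep_3&2\ep_2&\ep_1-\ep_3&\ep_1+\ep_2
\end{array}
$$
No sum of two of these roots is a root, so the $f_{\ga_a}$ commute. In all
three cases the supports of $\ga_1,\ga_2,\ga_3,\ga_4$ are
$$
\{2\},\qquad\{2,3\},\qquad\{1,2\},\qquad\{1,2,3\}.
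$$
We define $\beta$ and $\La$ by \eqref{beta}. In type $A_3$ this gives
$\La=2\om_1+4\om_2+2\om_3$.

\subsection{The weights}

Set
$$
\mu_1=2\om_1+\om_2,\qquad\mu_2=\om_2+2\om_3,\qquad\mu_3=\om_1+\om_3 .
$$

\begin{lem}\label{adapted}
The weights $\mu_1,\mu_2,\mu_3$ are adapted to $\Ga$. A subset $S$ of
$\{1,2,3,4\}$ is
\begin{itemize}
\item matched to $\mu_1$ if and only if it does not contain $\{1,2\}$;
\item matched to $\mu_2$ if and only if it does not contain $\{1,3\}$;
\item matched to $\mu_3$ if and only if it contains neither $\{1\}$ nor
$\{2,3,4\}$.
\end{itemize}
\end{lem}

\begin{proof}
For $\mu_1$, the elements $3$ and $4$ can both be sent to the vertex $1$. The
elements $1$ and $2$ must be sent to the vertex $2$, which can take only one
of them. The case of $\mu_2$ is symmetric. For $\mu_3$, the element $1$ cannot
be sent anywhere. Any two of the elements $2,3,4$ can be sent to the vertices
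$1$ and $3$, but not all three.

The $f_{\ga_a}$ commute, so it remains to check that $f_Sv_{\mu_i}=0$ for the
minimal unmatched sets $S$. We have $f_{\ga_1}v_{\mu_3}=0$ by (a). For the
other three sets we apply (b) with $\eta=\sum_{a\in S}\ga_a$. The inequality
in (b) can be tested in the root subsystem of rank three, with any
normalization of the form. The pairs $\big((\eta,\eta),\,2(\mu_i,\eta)\big)$
are as follows:
$$
\begin{array}{cl|ccc}
&\quad\eta&A_3&B_3&C_3\\ \hline
\mu_1&\ga_1+\ga_2&(6,4)&(5,4)&(10,6)\\
\mu_2&\ga_1+\ga_3&(6,4)&(6,4)&(6,4)\\
\mu_3&\ga_2+\ga_3+\ga_4&(10,8)&(9,7)&(14,12)
\end{array}
$$
In each pair the first number is the larger one.
\end{proof}

Suppose now that every $\la_j$ in \eqref{V} is one of $\mu_1,\mu_2,\mu_3$. Let
$Z_i$ be the set of parameters of the factors $V(\mu_i)$, and let
$Z=Z_1\sqcup Z_2\sqcup Z_3$. Lemma~\ref{adapted} determines the spectrum.

\begin{cor}\label{spectrum}
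The spectrum $X$ is obtained from the box
$(Z_1\cup Z_2)\times Z\times Z\times Z$ by removing the points that satisfy one
of the conditions
\begin{equation}\label{forbid}
t_1=t_2\in Z_1,\qquad t_1=t_3\in Z_2,\qquad t_2=t_3=t_4\in Z_3 .
\end{equation}
\end{cor}

\section{Dependence of the module on the parameters}

\subsection{Two monomials}

In this section $n=3$, $\la_i=\mu_i$ and $K=5$, so that $Z_i=\{z_i\}$.
Consider the polynomial
$$
p=(t_2-z_2)(t_3-z_1)(t_4-z_1)(t_4-z_2).
$$

\begin{lem}\label{two}
The only points of $X$ at which $p$ does not vanish are
$$
x'=(z_1,z_3,z_2,z_3),\qquad x''=(z_2,z_1,z_3,z_3).
$$
\end{lem}

\begin{proof}
At such a point $t_4=z_3$, $t_2\in\{z_1,z_3\}$ and $t_3\in\{z_2,z_3\}$. We use
\eqref{forbid}. If $t_1=z_1$, then $t_2=z_3$, and hence $t_3=z_2$. If
$t_1=z_2$, then $t_3=z_3$, and hence $t_2=z_1$. Both resulting points lie in
$X$, and $p$ is non-zero at them.
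\end{proof}

Thus $f_\Ga[p]v$ involves just two monomials of the $q$--character. They are
the highest monomial multiplied by
$$
A_{\ga_1,z_1}^{-1}A_{\ga_2,z_3}^{-1}A_{\ga_3,z_2}^{-1}A_{\ga_4,z_3}^{-1}
\qquad\text{and}\qquad
A_{\ga_1,z_2}^{-1}A_{\ga_2,z_1}^{-1}A_{\ga_3,z_3}^{-1}A_{\ga_4,z_3}^{-1}.
$$
Up to sign, the corresponding eigenvalues of $h\otimes t$ differ by
$\ell_h(x')-\ell_h(x'')=\kappa_\zb(h)$, where
\begin{equation}\label{kappa}
\kappa_\zb=(z_3-z_1)(\ga_2-\ga_1)+(z_2-z_3)(\ga_3-\ga_1)\in\h^* .
\end{equation}
If the two monomials differed by a transposition of two parameters, the
difference of the eigenvalues would be a multiple of a fixed weight. Here they
differ by a cycle of length three, and the line $\C\kappa_\zb$ moves with
$\zb$. We shall see that this line survives in the fusion product.

\subsection{A continuous family}

\begin{thm}\label{moduli}
Let $\g$ have rank at least three. For $\zb\in\Conf_8$ let $M(\zb)$ be the
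fusion product
$$
V(\mu_1)*V(\mu_2)*V(\mu_3)*V(\La)^{*5}
$$
with parameters $\zb$. If $M(\zb)$ and $M(\zb')$ are isomorphic as
$\g[t]$--modules, then
$$
\frac{z_3-z_1}{z_3-z_2}=\frac{z'_3-z'_1}{z'_3-z'_2}.
$$
\end{thm}

\begin{proof}
Let $\bar v\in M(\zb)$ be the class of $\wt v$, and put
$$
u=(f_{\ga_1}\otimes t^5)(f_{\ga_2}\otimes t^6)(f_{\ga_3}\otimes t^6)
(f_{\ga_4}\otimes t^7)\,\bar v .
$$
We claim that for $h\in\h$,
\begin{equation}\label{claim}
(h\otimes t)u=0\quad\Longleftrightarrow\quad\kappa_\zb(h)=0 .
\end{equation}

We have $(h\otimes t)\bar v=0$, since $(h\otimes t)\wt v\in F_0$. Set
$g=(\ell_h-\ell_h(x''))\,p$. The polynomial $\Pi g$ has degree at most $25$,
and its component of degree $25$ is $\ell_h\,t_1^5t_2^6t_3^6t_4^7$. By
\eqref{expand}, the vector $-(h\otimes t)u$ is therefore the class of
$f_\Ga[\Pi g]\,\wt v$ in $F_{25}/F_{24}$. We apply Proposition~\ref{key}(1)
with $r=4$, $K=5$, $d=4$. It shows that $(h\otimes t)u=0$ if and only if $g$
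coincides on $X$ with a polynomial of degree at most $4$.

By Lemma~\ref{two}, $g$ vanishes on $X\setminus\{x'\}$, and
$g(x')=\kappa_\zb(h)p(x')$. If $\kappa_\zb(h)=0$, then $g$ vanishes on $X$, so
$(h\otimes t)u=0$.

For the converse, consider the boxes
\begin{align*}
B'&=\{z_1\}\times\{z_2,z_3\}\times\{z_1,z_2\}\times\{z_1,z_2,z_3\},\\
B''&=\{z_2\}\times\{z_1,z_2\}\times\{z_1,z_3\}\times\{z_1,z_2,z_3\}.
\end{align*}
Both are contained in $X$, by Corollary~\ref{spectrum}. By
Lemma~\ref{box}(1), each of $\pa_{B'}$ and $\pa_{B''}$ sends a polynomial of
degree at most $4$ to its coefficient of $t_2t_3t_4^2$. So if $g$ coincides on
$X$ with such a polynomial, then $\pa_{B'}(g)=\pa_{B''}(g)$. But $x'$ lies in
$B'$ and not in $B''$. Hence $\pa_{B''}(g)=0$, while $\pa_{B'}(g)$ is a
non-zero multiple of $\kappa_\zb(h)$. This proves \eqref{claim}.

The weight space of $M(\zb)$ containing $\bar v$ has dimension one. An
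isomorphism $M(\zb)\to M(\zb')$ therefore sends $\bar v$, and hence $u$, to a
non-zero multiple of the corresponding vector. By \eqref{claim}, $\kappa_\zb$
and $\kappa_{\zb'}$ have the same kernel, so they are proportional. The weights
$\ga_2-\ga_1$ and $\ga_3-\ga_1$ are linearly independent, and the theorem
follows from \eqref{kappa}.
\end{proof}

\subsection{Associativity}

The fusion product is defined more generally for finite-dimensional graded
$\g[t]$--modules generated by a vector of degree zero. One replaces evaluation
at $z_j$ by the shift $t\mapsto t+z_j$. For two factors the result does not
depend on the parameters. Indeed, a translation of $t$ does not change the
associated graded module, and a dilation of $t$ does not change the isomorphism
class of a graded module. So each bracketing of a list of factors gives an
iterated fusion product, well defined up to isomorphism. Associativity would
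mean that it is isomorphic to the fusion product of all the factors at once.
Theorem~\ref{moduli} excludes this even for generic parameters.

\begin{cor}
Fix a bracketing of the eight factors in Theorem~\ref{moduli}. The iterated
fusion product can be isomorphic to $M(\zb)$ for at most one value of
$(z_3-z_1)/(z_3-z_2)$.
\end{cor}

\section{Dependence of the graded character on the parameters}

\subsection{The Hilbert function of the spectrum}

Now let $m\geq2$ and $n=3m$, and let each of $\mu_1,\mu_2,\mu_3$ occur $m$
times among the $\la_j$. Put
$$
P_i(t)=\prod_{z\in Z_i}(t-z),\qquad i=1,2,3 .
$$
These polynomials are pairwise coprime. For $k\geq0$ set
$$
\rho_k(\zb)=\dim\big(P_1\,\C[t]_{\leq k}+P_2\,\C[t]_{\leq k}
+P_3\,\C[t]_{\leq k}\big).
$$
This function is lower semicontinuous. By a {\em relation of degree at most $k$}
we mean a triple $(g_1,g_2,g_3)$ of elements of $\C[t]_{\leq k}$ with
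$\sum g_iP_i=0$. Then $\rho_k(\zb)\leq3(k+1)$, with equality exactly when there
is no non-zero relation of degree at most $k$.

\begin{prop}\label{hilbert}
For $0\leq k\leq m-2$ we have
$$
H_X(10m-6-k)=C_{m,k}+\rho_k(\zb),
$$
where the integer $C_{m,k}$ does not depend on $\zb$.
\end{prop}

\begin{proof}
We apply Lemma~\ref{box}(2) to the box of Corollary~\ref{spectrum}, for which
$D=11m-4$. Take $d=10m-6-k$, so that $e=m+k+1<2m$. Each side of the box has at
least $2m$ points. Hence a polynomial of degree at most $e$ is determined by its
values on the box. For the same reason, it vanishes at the points of the box
satisfying one of the conditions \eqref{forbid} if and only if it vanishes at
all such points of $\C^4$. Therefore
\begin{equation}\label{CB}
H_X(d)=|X|-\dim J,
\end{equation}
where $J$ is the space of polynomials of degree at most $e$ that vanish on the
three subsets of $\C^4$ defined by \eqref{forbid}. The number $|X|$ does not
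depend on $\zb$.

Introduce the coordinates $s=t_1$, $u=t_2-t_1$, $u'=t_3-t_1$, $y=t_4-t_2$. A
polynomial of degree at most $e$ is written as
$$
\sum_{i,j,l\geq0}c_{ijl}(s)\,u^i(u')^jy^l,\qquad\deg c_{ijl}\leq e-i-j-l .
$$
It vanishes on the first subset if and only if $P_1$ divides every $c_{0jl}$. It
vanishes on the second if and only if $P_2$ divides every $c_{i0l}$. Together
these conditions force $c_{00l}=0$, because $e<2m$. Let $N$ be the space of
polynomials satisfying both conditions. Its dimension does not depend on $\zb$.

Let $\phi:N\to\C[s,u]$ be the substitution $u'=u$, $y=0$, that is, the
restriction to $t_2=t_3=t_4$. Write $L_i=P_i\,\C[t]_{\leq k}$. The coefficient
of $u$ in the image of a polynomial is $c_{010}+c_{100}$, which is an arbitrary
element of $L_1+L_2$. For $i\geq2$ the coefficient of $u^i$ is subject only to
the degree bound, since no condition is imposed on $c_{i-1,1,0}$. Thus
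\begin{equation}\label{image}
\phi(N)=\{uQ(s)+u^2c(s,u)\mid Q\in L_1+L_2,\ \deg c\leq e-2\}.
\end{equation}
We have $L_1\cap L_2=0$, as $m+k<2m$. So the dimensions of $\phi(N)$ and of
$\ker\phi$ do not depend on $\zb$.

Put $s'=s+u=t_2$. The difference $Q(s)-Q(s')$ is $u$ times a polynomial of
degree at most $e-2$. Hence \eqref{image} remains true with $s'$ in place of
$s$. An element of $N$ vanishes on the third subset if and only if its image
$uQ(s')+u^2c(s',u)$ is divisible by $P_3(s')$. This means that $Q\in L_3$ and
that $P_3(s')$ divides $c$. The admissible polynomials $c$ form a space whose
dimension does not depend on $\zb$. So, up to a constant, $\dim J$ equals
$$
\dim\big((L_1+L_2)\cap L_3\big)=3(k+1)-\rho_k(\zb).
$$
Substituting this into \eqref{CB} completes the proof.
\end{proof}

\subsection{Example}

Let $m=2$ and $K=15$, so that there are $21$ factors. Propositions~\ref{key}
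and~\ref{hilbert}, with $k=0$ and $d=14$, give
$$
\dim F_{74}[\beta]=C_{2,0}+\dim(\C P_1+\C P_2+\C P_3)+R_{14}(\zb).
$$
Take $Z_1=\{1,-1\}$, $Z_2=\{2,-2\}$, $Z_3=\{3,-3\}$, and any admissible values
of the other fifteen parameters. Then $P_1,P_2,P_3$ span a space of dimension
two. If the parameter $3$ is moved slightly, they span a space of dimension
three, while $R_{14}$ does not decrease. Hence $\dim F_{74}[\beta]$ increases,
and the graded character changes.

\subsection{General case}

\begin{thm}\label{jump}
Let $\g$ have rank at least three, and let $m\geq2$. As $\zb$ ranges over
$\Conf_{13m-5}$, the fusion product
$$
V(\mu_1)^{*m}*V(\mu_2)^{*m}*V(\mu_3)^{*m}*V(\La)^{*(10m-5)}
$$
has at least $\lfloor m/2\rfloor+1$ different graded characters.
\end{thm}

We shall move $P_3$ in several steps, raising the least degree of a relation by
one each time. Fix disjoint $m$--element sets $Z_1,Z_2\subset\C$. For
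$0\leq j\leq m/2$ define the vector space
$$
T_j=\{P\in\C[t]_{\leq m}\mid
t^jP\in P_1\,\C[t]_{\leq j}+P_2\,\C[t]_{\leq j}\}.
$$
If $P_3\in T_j$, there is a non-zero relation of degree at most $j$, of the form
$(g_1,g_2,t^j)$.

\begin{lem}\label{chain}
Let $1\leq j\leq m/2$. Then $T_{j-1}$ is a proper subspace of $T_j$. If
$P_3\in T_j\setminus T_{j-1}$, there is no non-zero relation of degree at most
$j-1$.
\end{lem}

\begin{proof}
Multiplying by $t$ shows that $T_{j-1}\subset T_j$. For $0\leq i\leq m/2$ the
space $P_1\C[t]_{\leq i}+P_2\C[t]_{\leq i}$ has dimension $2i+2$. It maps onto
$\C[t]/(t^i)$, because $P_1(0)$ and $P_2(0)$ are not both zero. The kernel of
this map is $t^iT_i$, so $\dim T_i=i+2$. This gives the first assertion.

Let $P_3\in T_j$, with relation ${\mathbf g}=(g_1,g_2,t^j)$. Suppose that
${\mathbf g}'$ is a non-zero relation of degree at most $j-1$. The cross product
${\mathbf g}\times{\mathbf g}'$ is a multiple of $(P_1,P_2,P_3)$ over $\C(t)$.
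Since $P_1$ and $P_2$ are coprime, it is a multiple over $\C[t]$. Its entries
have degree at most $2j-1<m$, so it is zero.

Hence ${\mathbf g}$ and ${\mathbf g}'$ are polynomial multiples of one triple
whose entries have no common factor, and this triple has degree at most $j-1$.
So the entries of ${\mathbf g}$ have a non-constant common divisor. It divides
$t^j$, and therefore $t$ divides ${\mathbf g}$. The relation ${\mathbf g}/t$
shows that $P_3\in T_{j-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{jump}]
Put $K=10m-5$, and let $d_k=10m-6-k$ for $0\leq k\leq m-2$. The number
$$
\Theta(\zb)=\sum_{k=0}^{m-2}\dim F_{4K+d_k}[\beta]
$$
is determined by the graded character. Since $d_k<K$, Propositions~\ref{key}
and~\ref{hilbert} give
\begin{equation}\label{theta}
\Theta(\zb)=\sum_{k=0}^{m-2}\big(C_{m,k}+\rho_k(\zb)+R_{d_k}(\zb)\big).
\end{equation}
We construct points $\zb^{(j)}$, $0\leq j\leq\lfloor m/2\rfloor$, such that
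$P_3\in T_j$ at $\zb^{(j)}$ and the numbers $\Theta(\zb^{(j)})$ strictly
increase.

Choose $c\neq0,1$ that is not a critical value of the rational function
$P_1/P_2$. Then $P_1-cP_2\in T_0$ has $m$ distinct roots, none of them in
$Z_1\cup Z_2$. Take these roots as $Z_3$, and complete $Z_1,Z_2,Z_3$ in any way
to a point $\zb^{(0)}\in\Conf_{13m-5}$.

Suppose that $\zb^{(j-1)}$ has been constructed, with polynomial
$P_3\in T_{j-1}$. Choose $P\in T_j\setminus T_{j-1}$. For small
$\varepsilon\neq0$ the polynomial $P_3+\varepsilon P$ lies in
$T_j\setminus T_{j-1}$, and it has $m$ distinct roots close to those of $P_3$.
Let $\zb^{(j)}$ be obtained by replacing $Z_3$ with these roots.

By lower semicontinuity, if $\varepsilon$ is small enough, no term of
\eqref{theta} decreases in passing from $\zb^{(j-1)}$ to $\zb^{(j)}$. On the
other hand, $\rho_{j-1}(\zb^{(j-1)})<3j$, whereas $\rho_{j-1}(\zb^{(j)})=3j$ by
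Lemma~\ref{chain}. This term occurs in \eqref{theta}, because
$j-1\leq m/2-1\leq m-2$. Hence $\Theta(\zb^{(j)})>\Theta(\zb^{(j-1)})$, and the
graded characters at the points $\zb^{(j)}$ are pairwise different.
\end{proof}

\begin{rem}
The graded character is determined by the graded multiplicities of the
irreducible $\g$--modules. Theorem~\ref{jump} therefore shows that these
multiplicities can depend on $\zb$. By semicontinuity they are constant on a
dense Zariski open subset of the space of parameters. So the generalized Kostka
polynomials attached to an arbitrary list of highest weights remain well
defined, provided that the parameters are taken to be generic.\qed
\end{rem}

\end{document}
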